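\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{dfn*}{Definition}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\scalar}[1]{\langle #1 \rangle}

\begin{document}

\title{A Caffarelli-Type Theorem for All Log-Concave Measures\\ via an Exponential Source}
\author{Claude}
\date{Autonomous unpublished manuscript}
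\maketitle

\begin{abstract}
Caffarelli's theorem exhibits every measure which is more log-concave than the Gaussian as a Lipschitz image of it. We prove a counterpart for arbitrary log-concave targets: every isotropic log-concave probability measure on $\R^n$ is the push-forward of a product of exponential measures by a globally Lipschitz map with constant $C\sqrt{\log n}$. The product is at most countable, and is finite when the target has compact support. No symmetry or uniform convexity is assumed; earlier bounds for convex bodies were of the order of the diameter. We prove the result in a stronger form, in which all but $O(n\log n)$ coordinates of the source are measured in the $\ell_\infty$-norm, and in this form the order $\sqrt{\log n}$ is optimal. The map is assembled from the reverse heat flow of Kim and Milman and a metric star whose rays carry the tails of the target. As applications, we decompose a log-concave vector into a Lipschitz image of a Gaussian and a remainder with an exponential tail, and extend Pisier's inequality to log-concave measures.
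\end{abstract}

\section{Introduction}

Many inequalities are proved by showing that one measure is a Lipschitz image of another. The basic result of this kind is due to Caffarelli \cite{Caf}. Write $\gamma_n$ for the standard Gaussian measure on $(\R^n,|\cdot|)$.

\begin{thm*}[Caffarelli]
If $V$ is convex and $\nu=\exp(-V)\gamma_n$ is a probability measure, then there is a $1$-Lipschitz map pushing forward $\gamma_n$ onto $\nu$.
\end{thm*}

Kim and Milman \cite{KM} found a second construction of such a map, by running a heat flow backwards, and used it to treat other sources. One of these is the product $\eta^n$ of two-sided exponential measures,
\[
\eta:=\tfrac12 e^{-|t|}\,dt ~.
\]
For this source their targets are the measures $\exp(-V)\eta^n$ with $V$ convex and invariant under all changes of signs of the coordinates. In both theorems the target is assumed to be more log-concave than the source. Our aim is a theorem which assumes log-concavity alone.

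We first fix the terminology. A probability measure $\nu$ on $\R^n$ is \emph{log-concave} if it has a density $\exp(-V)$ with $V:\R^n\to\R\cup\{+\infty\}$ convex. It is \emph{isotropic} if it is centered and $\Cov(\nu)=\Id$. Let $\psi_\nu$ be the least constant such that
\[
\min(\nu(A),1-\nu(A))\le \psi_\nu\,\nu^+(A)\qquad\text{for all Borel sets } A ~,
\]
where $\nu^+$ denotes Minkowski's boundary measure. For log-concave $\nu$, the number $\psi_\nu^2$ is finite and is equivalent, up to universal factors, to the Poincar\'e constant of $\nu$ \cite{Led,Mil}. The conjecture of Kannan, Lov\'asz and Simonovits \cite{KLS} was recently proved by Bizeul, Klartag and Lehec \cite[Theorem 1.1]{BKL}, building on work of Song and Zhang \cite{SZ} (see also \cite{BaK}). It states that
\begin{equation}\label{eq:KLS}
\psi_\nu\le C\,\|\Cov(\nu)\|_{op}^{1/2}\qquad\text{for every log-concave }\nu ~.
\end{equation}
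Here and below, $c,C$ denote positive universal constants.

It is natural to ask whether all of these measures are Lipschitz images of one model. The Gaussian cannot be that model, since its Lipschitz images have sub-Gaussian tails. The obvious candidate is the product of exponential measures, which has the heaviest tails that log-concavity permits. Motivated by the KLS conjecture, Kolesnikov \cite[Problem 4.1]{Kol} asked for Lipschitz estimates on the optimal map from a Gaussian or exponential product measure onto a convex body.

\subsection{Main Result}

For an at most countable set $I$, let $\eta^I$ be the product measure on $\R^I$. When $I$ is infinite, the distances $\|z-z'\|_2$ and $\|z-z'\|_\infty$ may take the value $+\infty$.

\begin{thm}\label{thm:main1}
Let $\nu$ be an isotropic log-concave measure on $\R^n$, $n\ge2$. There exist an at most countable set $I$ and a Borel map $T:\R^I\to\R^n$ pushing forward $\eta^I$ onto $\nu$, such that
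\[
|T(z)-T(z')|\le C\sqrt{\log n}\;\|z-z'\|_2\qquad\forall z,z'\in\R^I ~.
\]
If $\nu$ has compact support, for instance if it is uniform on a convex body, then $I$ may be taken finite.
\end{thm}

The image measure is exactly $\nu$, and the estimate has no exceptional set. Since $\gamma_1$ is a Lipschitz image of $\eta$, Theorem \ref{thm:main1} follows from (\ref{eq:KLS}) and the following stronger statement.

\begin{thm}\label{thm:main2}
Let $\nu$ be a log-concave measure on $\R^n$, $n\ge2$. There exist $d\le Cn\log n$, an at most countable set $I$ (finite if $\nu$ has compact support), and a Borel map $T:\R^d\times\R^I\to\R^n$ pushing forward $\gamma_d\otimes\eta^I$ onto $\nu$, such that
\begin{equation}\label{eq:main}
|T(g,z)-T(g',z')|\le L\,\big(|g-g'|+\|z-z'\|_\infty\big)\qquad\forall g,g',z,z' ~,
\end{equation}
with $L=C\psi_\nu\sqrt{\log n}$. The factor $\sqrt{\log n}$ is optimal: for $\nu=\eta^n$ we have $\psi_\nu\le C$, while (\ref{eq:main}) forces $L\ge c\sqrt{\log n}$, whatever $d$ and $I$ may be.
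\end{thm}

\begin{rmk*}
The proof of Theorem \ref{thm:main2} does not use (\ref{eq:KLS}). With Klartag's earlier bound $\psi_\nu\le C\sqrt{\log n}$ for isotropic $\nu$ \cite{Kl}, it already gives Theorem \ref{thm:main1} with $C\log n$. We do not know whether the factor $\sqrt{\log n}$ is needed in Theorem \ref{thm:main1} itself.
\end{rmk*}

To our knowledge, the previous Lipschitz bounds for general log-concave targets all depend on the diameter $D$ of the support. Kolesnikov obtained $C\sqrt n\,D$ for the Brenier map (see \cite[Theorem 4.2]{Kol}). From a Gaussian source, the bound $CD$ was proved by Mikulincer and Shenfeld for the heat-flow and Brownian transport maps \cite{MS2,MS1}, and by Gw\'o\'zd\'z for the Brenier map \cite{Gw}. An isotropic convex body has $D\ge\sqrt{2n}$, and $D$ is of order $n$ for the simplex. Without a bound on $D$, there are growth estimates for the Brenier map \cite{CF}, and poly-logarithmic bounds on the \emph{moments} of the derivative of the Brownian transport map \cite[Theorem 1.4]{MS1}. Other uniform bounds concern special targets, such as $\ell_p$-balls \cite{LW} or log-Lipschitz perturbations of uniformly log-concave measures \cite{FMS}. Our map is not the Brenier map, and its source has more than $n$ coordinates. The idea of enlarging the source is taken from \cite{MS1}.

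\subsection{The Construction}

Normalize $\psi_\nu$ to be of order one. The reverse heat flow provides a contraction $R$ which pushes forward the convolution of $\nu$ with a Gaussian back onto $\nu$. Adding Gaussian noise and then applying $R$ is therefore a Markov chain with invariant measure $\nu$. After $k$ steps its position is $C\sqrt k$-Lipschitz in the noise. We show that for $k$ of order $\log n$, two stationary copies driven by the same noise are at bounded distance in mean square.

Thus the starting point is almost irrelevant. It cannot be dropped altogether, because it is responsible for the exponential tails of $\nu$. We round it to a small cube, and it remains to choose this cube at random in a Lipschitz manner. The exponential coordinates are used for this choice, through the following space.

\begin{dfn*}
The \emph{star} $\St_I$ is the union of the rays $\{a\}\times[0,\infty)$, $a\in I$, glued at their origins to a point $o$, with the path metric $\dist$. An \emph{exponential star} is a star with a probability measure $\varsigma$ such that:
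\begin{enumerate}
\item $\varsigma(\{o\})\ge1/2$, and on the rest of the ray $a$ the measure $\varsigma$ has density $q_ae^{-t}$, for some $q_a>0$;
\item $\varsigma$ is the push-forward of $\eta^I$ by a Borel map $\Sigma$ with $\dist(\Sigma(z),\Sigma(z'))\le2\|z-z'\|_\infty$.
\end{enumerate}
\end{dfn*}

Each ray will describe a path of cubes, leading from the bulk of $\nu$ to some final cube. After Gaussian smoothing, this produces a measure whose density agrees with that of the smoothed $\nu$ up to a constant factor, at every point. A further flow removes this factor, and the reverse heat flow removes the smoothing.

\subsection{The Reduction}

The main step is the following dimension-free statement, which does not involve convexity. Let $\varphi_s$ be the density of the centered Gaussian measure on $\R^n$ with covariance $s\,\Id$. In a graph, let $\Gamma(A)$ be the set of vertices which belong to $A$ or are adjacent to a vertex of $A$. All our graphs have a loop at each vertex.

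\begin{thm}\label{thm:main3}
There are universal constants $\sigma,K\ge1$ with the following property. Let $\Q$ be a locally finite, at most countable graph, and let $p=(p_Q)_{Q\in\Q}$ be a probability vector with positive entries. Let $\Phi_Q:\R^m\to\R^n$, $Q\in\Q$, be $1$-Lipschitz maps. Assume that:
\begin{enumerate}
\item[(a)] $p(\Gamma(A))\ge\min(2p(A),1/2)$ for all $A\subset\Q$;
\item[(b)] $|\Phi_Q-\Phi_{Q'}|\le1$ on $\R^m$ whenever $Q,Q'$ are adjacent;
\item[(c)] $\sum_{Q,Q'}p_Qp_{Q'}\int|\Phi_Q-\Phi_{Q'}|^2d\gamma_m\le1$.
\end{enumerate}
Set $\nu:=\sum_Qp_Q(\Phi_Q)_*\gamma_m$. Then there exist an exponential star $(\St_I,\varsigma)$, with $I$ finite if $\Q$ is, and a map $Y:\R^m\times\St_I\to\R^n$ which is $K$-Lipschitz in each variable, such that $\lambda:=Y_*(\gamma_m\otimes\varsigma)$ satisfies
\[
K^{-1}\,\nu*\varphi_\sigma\le\lambda*\varphi_\sigma\le K\,\nu*\varphi_\sigma\qquad\text{on }\R^n ~.
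\]
\end{thm}

Here is an outline of the proof. All rays must give the same map at $o$, and we take it to be the average $b=\sum_Qp_Q\Phi_Q$. Along a ray we first move linearly from $b(\omega)$ to some $\Phi_{Q_0}(\omega)$, and then follow a path in the graph. By (c) the first segment is short for most $\omega$, but it may be very long for some. This causes two difficulties. The interior of a long segment may receive much more mass than $\nu$ allows, while its far end receives too little, since the mass of a ray decays exponentially.

We deal with both by letting the law of $\omega$ vary along the ray. It penalizes those $\omega$ for which the segment is still being traversed, and rewards those for which it has been completed. These laws are all uniformly log-concave, so a version of Caffarelli's theorem with a parameter generates them from a single Gaussian vector.

\subsection{Applications}

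Every inequality which passes to Lipschitz images can now be transferred from $\eta^I$ to an arbitrary log-concave measure. The star gives more. We show that an isotropic log-concave vector is the sum of a $C\sqrt{\log n}$-Lipschitz image of a Gaussian vector and a remainder whose \emph{Euclidean norm} is dominated by $C\sqrt{\log n}$ times one exponential variable, independent of the Gaussian. We also obtain Pisier's inequality for log-concave measures and arbitrary Banach spaces. Finally, we treat the perturbations of $\eta^n$ from \cite{KM} assuming only that $V$ is even.

\subsection{Organization}

Theorem \ref{thm:main3} is proved in Section \ref{sec2}. In Section \ref{sec3} we verify its hypotheses for log-concave measures and construct the maps of Theorems \ref{thm:main1} and \ref{thm:main2}. Section \ref{sec4} contains the applications. Section \ref{sec5} proves the optimality assertion and lists what remains open.

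\section{Proof of Theorem \ref{thm:main3}}\label{sec2}

We write $A\asymp B$ if $cB\le A\le CB$, and identify absolutely continuous measures with their densities. A function $W$ is called $\alpha$-convex if $W-\frac\alpha2|x|^2$ is convex. By the Brascamp--Lieb inequality \cite{BL}, the probability measure proportional to $\exp(-W)$ then satisfies the Poincar\'e inequality with constant $1/\alpha$. We also use Gaussian concentration in the form $\int e^f d\gamma_m\le\exp(\int fd\gamma_m+\mathrm{Lip}(f)^2/2)$; see \cite{BGL}.

Under the assumptions of Theorem \ref{thm:main3}, set
\[
b:=\sum_Qp_Q\Phi_Q ~,\qquad v^2:=\sum_Qp_Q|\Phi_Q-b|^2 ~,\qquad r_Q^2:=\sum_{Q'}p_{Q'}|\Phi_Q-\Phi_{Q'}|^2=|\Phi_Q-b|^2+v^2 ~.
\]
By (c), $r_Q$ is finite somewhere, so by the triangle inequality in $\ell_2(p)$ it is finite everywhere and $2$-Lipschitz. Hence $b$ is well defined and $1$-Lipschitz, and $v$ is $2$-Lipschitz. Define the set of \emph{good} vertices by
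\[
\G:=\Big\{Q\in\Q\ ;\ \int r_Q^2\,d\gamma_m\le4\Big\} ~.
\]
By (c) and Markov's inequality, $p(\Q\setminus\G)\le1/4$.

\subsection{Choosing a ray}

The first lemma is a variant of the familiar device of sampling an index by a race of exponential variables. We keep track of the margin of the winner.

\begin{lem}\label{lem:star}
Let $(\lambda_a)_{a\in I}$ be positive numbers with $\sum_a\lambda_a\le1/2$. Then there is an exponential star $(\St_I,\varsigma)$ with $\lambda_a/2\le q_a\le\lambda_a$ for all $a$.
\end{lem}

\begin{proof}
For $z\in\R^I$ put
\[
y_a:=|z_a|+\log\lambda_a ~,\qquad M_a:=\max\Big(0,\sup_{a'\ne a}y_{a'}\Big)\in[0,\infty] ~,\qquad H_a:=(y_a-M_a)_+ ~.
\]
At most one $H_a$ is positive. Let $\Sigma(z)=(a,H_a)$ if $H_a>0$, and $\Sigma(z)=o$ if all of them vanish.

Suppose that $\delta=\|z-z'\|_\infty<\infty$. Then $|H_a-H_a'|\le2\delta$ for each $a$. If $H_a>0$ and $H'_{a'}>0$ with $a\ne a'$, then
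\[
H_a+H'_{a'}\le(y_a-y_{a'})+(y'_{a'}-y'_a)\le2\delta ~.
\]
Hence $\dist(\Sigma(z),\Sigma(z'))\le2\delta$ in all cases.

Under $\eta^I$, the variable $|z_a|$ is standard exponential and independent of $M_a$. Therefore $\P(H_a>t)=q_ae^{-t}$ for $t\ge0$, where $q_a=\lambda_a\E e^{-M_a}$. Finally,
\[
1\ge\E e^{-M_a}\ge\P(M_a=0)=\prod_{a'\ne a}(1-\lambda_{a'})\ge1/2 ~. \qedhere
\]
\end{proof}

\subsection{Paths from the good vertices}

The rays will be indexed by paths $a=(Q_0,\ldots,Q_\ell)$ in the graph, of length $\ell=\ell(a)\ge0$.

\begin{lem}\label{lem:paths}
There exist an at most countable set $I$ of paths with $Q_0\in\G$, finite if $\Q$ is finite, and weights $\pi_a>0$, $a\in I$, such that for all $Q\in\Q$ and $j\ge0$,
\begin{equation}\label{eq:paths}
\sum_{a\,:\,Q_\ell=Q}\pi_a\ge\frac{p_Q}2 ~,\qquad\qquad\sum_{a\,:\,\ell\ge j,\ Q_{\ell-j}=Q}\pi_a\le2^{-j}p_Q ~.
\end{equation}
\end{lem}

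\begin{proof}
Let $q$ be a measure on $\Q\setminus\G$ with $q\le\theta p$, where $\theta>0$. By (a), for every $A\subset\Q$,
\[
q(A)\le\theta\min(p(A),1/4)\le\tfrac\theta2\,p(\Gamma(A)) ~.
\]
This is Hall's condition. It yields numbers $f(Q,Q')\ge0$, vanishing unless $Q$ and $Q'$ are adjacent, with
\[
\sum_{Q'}f(Q,Q')=q(Q) ~,\qquad\sum_Qf(Q,Q')\le\tfrac\theta2\,p_{Q'} ~.
\]
Indeed, for finitely supported $q$ this is the max-flow min-cut theorem. In general, restrict $q$ to an increasing sequence of finite sets and take a subsequential limit; both sums have finitely many terms by local finiteness. In other words, one random step along an edge takes $q$ to a measure bounded by $\frac\theta2p$.

Now construct a process $\xi_0,\xi_1,\ldots$ with $\xi_0\sim p$, stopped at the first time $\tau$ at which it lies in $\G$. Assume inductively that
\[
\P(\tau\ge j,\ \xi_j=Q)\le2^{-j}p_Q\qquad\forall Q\in\Q ~.
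\]
Apply the previous paragraph to the restriction of this measure to $\Q\setminus\G$, with $\theta=2^{-j}$, and use the resulting step to define $\xi_{j+1}$. This gives the same bound for $j+1$. In particular $\P(\tau\ge j)\le2^{-j}$, so $\tau<\infty$ almost surely.

Let $\pi$ be the law of the reversed path $(\xi_\tau,\ldots,\xi_0)$, and let $I$ be its support. Then (\ref{eq:paths}) holds, and the first sum equals $p_Q$. If $\Q$ is finite, choose $j_0$ with $2^{-j_0}\le\min_Qp_Q/2$ and discard the paths of length at least $j_0$.
\end{proof}

\subsection{Tilting the Gaussian along a ray}

We need versions of $v$ and $r_Q$ with controlled second derivatives. They are supplied by the regularization of Lasry and Lions \cite{LL}, applied to the square of the function.

\begin{lem}\label{lem:LL}
To every $2$-Lipschitz $f:\R^m\to[0,\infty)$ one can assign a function $\hat f\in C^{1,1}(\R^m)$ such that
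\[
1+f^2\le\hat f^{\,2}\le1+4f^2 ~,\qquad|\nabla\hat f|\le4 ~,\qquad\|D^2\hat f\|_{op}\le32/\hat f\quad\text{a.e.} ~,
\]
and such that $f_1\le f_2$ implies $\hat f_1\le\hat f_2$.
\end{lem}

\begin{proof}
Set
\[
u(z):=\inf_y\{f(y)^2+4|z-y|^2\} ~,\qquad\zeta(x):=\sup_z\{u(z)-8|x-z|^2\} ~,\qquad\hat f:=\sqrt{1+2\zeta} ~.
\]
These operations are monotone. Since $f(x)^2\le2f(y)^2+8|x-y|^2$ for all $x,y$, we have $f^2/2\le u\le f^2$ and $u\le\zeta\le2f^2$. This gives the first assertion.

The function $\zeta+8|x|^2$ is convex, being a supremum of affine functions. Similarly $u-4|z|^2$ is concave. Hence
\[
u(z)-8|x-z|^2-8|x|^2=\big(u(z)-4|z|^2\big)-4|z-2x|^2
\]
is jointly concave in $(x,z)$, and so its supremum over $z$, namely $\zeta-8|x|^2$, is concave. Thus $\nabla\zeta$ is $16$-Lipschitz. As $\zeta\ge0$, evaluating $\zeta$ at $x-\nabla\zeta(x)/16$ gives $|\nabla\zeta|^2\le32\zeta$. The remaining assertions follow from $\nabla\hat f=\nabla\zeta/\hat f$ and $D^2\hat f=(D^2\zeta-\nabla\hat f\otimes\nabla\hat f)/\hat f$.
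\end{proof}

Put $w:=\hat v$ and $N_Q:=\hat r_Q$. Then
\begin{equation}\label{eq:wN}
\max(1,v)\le w\le N_Q ~,\qquad|\Phi_Q-b|\le N_Q ~.
\end{equation}
Let $\chi\in C^{1,1}([0,\infty))$ be equal to $1$ on $[0,1]$, to $\cos^2(\frac\pi2(u-1))$ on $[1,2]$, and to $0$ on $[2,\infty)$. For $Q\in\G$ and $h\ge0$, writing $N=N_Q$, define a function on $\R^m$ by
\begin{equation}\label{eq:U}
U_{Q,h}:=w^2\,\chi(h/w)+hN\,\chi(h/N)-2N\big(1-\chi(h/N)\big) ~.
\end{equation}
The first two terms are the penalty mentioned in the Introduction, and the third is the reward.

\begin{lem}\label{lem:U}
For $Q\in\G$ the following hold.
\begin{enumerate}
\item $U_{Q,0}=w^2$, which does not depend on $Q$. The gradient $\nabla U_{Q,h}(\omega)$ is $C_0$-Lipschitz in each of the variables $\omega$ and $h$, with $C_0$ universal.
\item $\int\exp(-\eps U_{Q,h})\,d\gamma_m\asymp1$ for all $h\ge0$ and $0<\eps\le1/4$.
\item At every point of $\R^m$,
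\begin{align}
2U_{Q,h}&\ge w^2+hN&&\text{if }\ 0\le h\le N ~,\label{eq:U1}\\
h+U_{Q,h}&\ge(2N-h)^2-(2N-h)&&\text{if }\ N\le h\le2N ~,\label{eq:U2}\\
U_{Q,h}&=-2N&&\text{if }\ h\ge2N ~.\label{eq:U3}
\end{align}
\end{enumerate}
\end{lem}

\begin{proof}
1. The value at $h=0$ is clear. Each term of (\ref{eq:U}) has the form $f^j\beta(h/f)$, where $f\in\{w,N\}$, $j\in\{1,2\}$, and $\beta$ is a fixed $C^{1,1}$ function which is constant on $[2,\infty)$. Its gradient is
\[
f^{j-1}\,\tilde\beta(h/f)\,\nabla f ~,\qquad\tilde\beta(u):=j\beta(u)-u\beta'(u) ~,
\]
and $\tilde\beta$ is Lipschitz and constant on $[2,\infty)$. The local Lipschitz constant of this gradient is at most $Cf^{j-2}|\nabla f|$ in $h$, and at most $Cf^{j-2}|\nabla f|^2+Cf^{j-1}\|D^2f\|_{op}$ in $\omega$. Both are bounded, by Lemma \ref{lem:LL} and since $f\ge1$.

2. We have $-2N\le U_{Q,h}\le3N^2$. Since $Q$ is good, $\int N^2d\gamma_m\le17$. The lower bound follows from Jensen's inequality, and the upper bound from Gaussian concentration for the $4$-Lipschitz function $N$.

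3. If $h\le w$ then $U_{Q,h}=w^2+hN$. If $w<h\le N$ then $U_{Q,h}\ge hN\ge w^2$. This proves (\ref{eq:U1}). If $h=2N-s$ with $0\le s\le N$, then $\chi(h/N)=\sin^2(\frac{\pi s}{2N})\ge s^2/N^2$. Hence $h+U_{Q,h}\ge h+s^2-2N=s^2-s$, which is (\ref{eq:U2}). Finally, (\ref{eq:U3}) follows from $w\le N$.
\end{proof}

The tilted measures will be generated by the following proposition. Its proof is postponed to Subsection \ref{subsec:heat}.

\begin{prop}\label{prop:param}
Let $(\Theta,\delta)$ be a separable metric space and $\alpha>0$. Let $W_\theta:\R^m\to\R$, $\theta\in\Theta$, be $\alpha$-convex functions such that $W_\theta-W_{\theta'}$ is $\delta(\theta,\theta')$-Lipschitz for all $\theta,\theta'$. Then there are maps $\Omega_\theta:\R^m\to\R^m$, pushing forward $\gamma_m$ onto the probability measure proportional to $\exp(-W_\theta)$, such that
\[
|\Omega_\theta(g)-\Omega_{\theta'}(g')|\le\alpha^{-1/2}|g-g'|+\alpha^{-1}\delta(\theta,\theta') ~.
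\]
\end{prop}

\subsection{The map and its law}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Fix $\eps:=\min(1/4,1/(2C_0))$ and $\sigma:=1/\eps$. Let $I$ and $\pi$ be given by Lemma \ref{lem:paths}. By (\ref{eq:paths}),
\begin{equation}\label{eq:sum}
\sum_a\pi_ae^{\eps\ell(a)}\le\sum_{j\ge0}2^{-j}e^{j/4}<3 ~.
\end{equation}
Lemma \ref{lem:star}, with $\lambda_a=\pi_ae^{\eps\ell(a)}/6$, thus gives an exponential star with $q_a\asymp\pi_ae^{\eps\ell(a)}$. It is convenient to use the coordinate $h=t/\eps$ on its rays, so that the density on the ray $a$ becomes $q_a\eps e^{-\eps h}$.

\medskip\noindent\textbf{Definition of $Y$.}
Let $a=(Q_0,\ldots,Q_\ell)\in I$, and write $N=N_{Q_0}$. Define $\Phi_a(u,\omega)$, $u\ge0$, to be $\Phi_{Q_j}(\omega)$ at $u=j\le\ell$, linear in $u$ between consecutive integers, and constant for $u\ge\ell$. By (b), it is $1$-Lipschitz in each variable. Set
\[
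P_a(h,\omega):=\begin{cases}
b(\omega)+\dfrac h{N(\omega)}\big(\Phi_{Q_0}(\omega)-b(\omega)\big)&0\le h\le N(\omega) ~,\\[2mm]
\Phi_{Q_0}(\omega)&N(\omega)\le h\le2N(\omega) ~,\\[1mm]
\Phi_a\big(h-2N(\omega),\omega\big)&h\ge2N(\omega) ~.
\end{cases}
\]
This function is continuous. It is $C$-Lipschitz, because $|\nabla N|\le4$ and $|\Phi_{Q_0}-b|\le N$. Also $P_a(0,\cdot)=b$ for every $a$.

Next, let $W_{a,h}(\omega):=|\omega|^2/2+\eps U_{Q_0,h}(\omega)$. By Lemma \ref{lem:U}(1), these functions are $\frac12$-convex, they agree at $h=0$, and $W_{a,h}-W_{a,h'}$ is $\frac12|h-h'|$-Lipschitz. So Proposition \ref{prop:param} applies with the star as parameter space, and yields maps $\Omega_{a,h}$. Define
\[
Y\big(g,(a,h)\big):=P_a\big(h,\Omega_{a,h}(g)\big) ~.
\]
This is well defined at $o$, and is $C$-Lipschitz in each variable.

\medskip\noindent\textbf{The law of $Y$.}
Write $\varphi=\varphi_\sigma$, fix $y\in\R^n$, and put
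\[
F_Q:=\int\varphi(y-\Phi_Q)\,d\gamma_m ~,\qquad F:=\sum_Qp_QF_Q=\nu*\varphi\,(y) ~.
\]
The law of $\Omega_{a,h}$ has density proportional to $\exp(-\eps U_{Q_0,h})$ with respect to $\gamma_m$. By Lemma \ref{lem:U}(2), the normalizing constants are of order one. Hence
\begin{equation}\label{eq:law}
\lambda*\varphi\,(y)\asymp J_o+\sum_a\pi_ae^{\eps\ell(a)}J_a ~,
\end{equation}
where
\[
J_o:=\int e^{-\eps w^2}\varphi(y-b)\,d\gamma_m ~,\qquad
J_a:=\int\!\!\int_0^\infty e^{-\eps(h+U_{Q_0,h}(\omega))}\,\varphi\big(y-P_a(h,\omega)\big)\,dh\,d\gamma_m(\omega) ~.
\]
We must show that the right-hand side of (\ref{eq:law}) is of order $F$. For any square-integrable random vector $V$ we have $\E|y-V|^2=|y-\E V|^2+\E|V-\E V|^2$, so Jensen's inequality gives
\begin{equation}\label{eq:Jensen}
\varphi(y-\E V)\le\exp\Big(\frac\eps2\,\E|V-\E V|^2\Big)\,\E\varphi(y-V) ~.
\end{equation}
Apply this, for fixed $\omega$, to $V=\Phi_Q(\omega)$ with $Q\sim p$. The mean is $b$ and the variance is $v^2\le w^2$. Therefore $J_o\le F$. We split $J_a$ according to the three ranges of $h$.

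\smallskip\noindent\emph{The range $h\le N$.} Put $\theta=h/N$. Let $V$ equal $\Phi_{Q_0}(\omega)$ with probability $\theta$, and otherwise equal $\Phi_Q(\omega)$ with $Q\sim p$. Then $\E V=P_a(h,\omega)$, and by (\ref{eq:wN}) and (\ref{eq:U1}),
\[
\E|V-\E V|^2=(1-\theta)v^2+\theta(1-\theta)|\Phi_{Q_0}-b|^2\le w^2+hN\le2U_{Q_0,h} ~.
\]
By (\ref{eq:Jensen}), the integrand is at most $e^{-\eps h}\,\E\varphi(y-V)$. So this range contributes at most $\eps^{-1}(F+F_{Q_0})$.

\smallskip\noindent\emph{The range $N\le h\le2N$.} By (\ref{eq:U2}), the contribution is at most
\[
F_{Q_0}\int_0^\infty e^{-\eps(s^2-s)}ds\le CF_{Q_0} ~.
\]

\smallskip\noindent\emph{The range $h\ge2N$.} By (\ref{eq:U3}) and the substitution $u=h-2N(\omega)$, the contribution is exactly
\[
\int_0^\infty e^{-\eps u}\int\varphi\big(y-\Phi_a(u,\omega)\big)\,d\gamma_m(\omega)\,du ~.
\]
The part $u\ge\ell$ equals $\eps^{-1}e^{-\eps\ell}F_{Q_\ell}$. For $u\in[j,j+1]$ with $j<\ell$, the point $\Phi_a(u,\omega)$ is a convex combination of two points at distance at most $1$. By (\ref{eq:Jensen}), this interval contributes at most $Ce^{-\eps j}(F_{Q_j}+F_{Q_{j+1}})$.

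\smallskip
Altogether,
\[
F_{Q_\ell}\le e^{\eps\ell}J_a\le Ce^{\eps\ell}F+C\sum_{j=0}^\ell e^{\eps j}F_{Q_{\ell-j}} ~.
\]
Multiplying by $\pi_a$, summing, and using (\ref{eq:paths}) and (\ref{eq:sum}), we obtain
\[
\frac F2\le\sum_a\pi_ae^{\eps\ell(a)}J_a\le CF+C\sum_{j\ge0}e^{\eps j}2^{-j}F\le C'F ~.
\]
In view of (\ref{eq:law}), this proves the theorem, modulo Proposition \ref{prop:param}.
\end{proof}

\subsection{Reverse heat flow with a parameter}\label{subsec:heat}

We recall the construction of Kim and Milman \cite{KM}, in the form used by Klartag and Putterman \cite{KP}. Let $\mu$ be log-concave, and let $\mu_s:=\mu*\varphi_s$, which is again log-concave. Let $X\sim\mu$, let $G$ be an independent standard Gaussian vector, and set
\[
e_s(y):=\E\big(X\mid X+\sqrt sG=y\big) ~,\qquad A_s(y):=De_s(y)=\frac1s\Cov\big(X\mid X+\sqrt sG=y\big) ~.
\]
The conditional law has a $\frac1s$-convex potential, so $0\le A_s\le\Id$. The heat equation can be written as $\partial_s\mu_s+\nabla\cdot(\mu_sV_s)=0$, where
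\begin{equation}\label{eq:velocity}
V_s(y):=-\frac12\nabla\log\mu_s(y)=\frac{y-e_s(y)}{2s} ~,\qquad DV_s=\frac{\Id-A_s}{2s}\ge0 ~.
\end{equation}
This field is smooth, and is globally Lipschitz in $y$, locally uniformly in $s>0$. For $0<u\le s$, let $R_{u,s}$ be its flow from time $s$ back to time $u$. It is a diffeomorphism pushing forward $\mu_s$ onto $\mu_u$, and a contraction since $DV_s\ge0$. Also $|R_{u,s}(0)|\le\int|x|d\mu_u+\int|x|d\mu_s$. Letting $u\to0$ along a subsequence, the Arzel\`a--Ascoli theorem shows that
\begin{equation}\label{eq:R}
\text{for every $s>0$ there is a contraction $R_s$ pushing forward $\mu_s$ onto $\mu$.}
\end{equation}

For a single $\theta$, Proposition \ref{prop:param} is Caffarelli's theorem. Closely related stability estimates appear in \cite{KMP,CPZ}. We include the short proof of the form we need.

\begin{proof}[Proof of Proposition \ref{prop:param}]
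By scaling we may assume $\alpha=1$. Let $\mu^\theta$ be the probability measure proportional to $\exp(-W_\theta)$, and mark the associated objects with a superscript $\theta$. The conditional laws now have $(1+\frac1s)$-convex potentials, so $A_s^\theta\le\frac1{1+s}\Id$ and $DV_s^\theta\ge\frac1{2(1+s)}\Id$.

Write $\delta=\delta(\theta,\theta')$, and interpolate linearly between $W_\theta$ and $W_{\theta'}$. Along the interpolation, the derivative of the conditional mean in a unit direction $\xi$ is minus the conditional covariance of $\scalar{X,\xi}$ and $(W_{\theta'}-W_\theta)(X)$. By the Poincar\'e inequality, this is at most $\frac s{1+s}\delta$ in absolute value. Hence $|V_s^\theta-V_s^{\theta'}|\le\frac\delta{2(1+s)}$ everywhere.

If $y_s,y_s'$ are trajectories of $V^\theta,V^{\theta'}$, it follows that for almost every $s$,
\[
\frac d{ds}|y_s-y_s'|\ge\frac{|y_s-y_s'|-\delta}{2(1+s)} ~.
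\]
So $(|y_s-y_s'|-\delta)/\sqrt{1+s}$ is non-decreasing. The maps $\Omega_\theta^k(g):=R^\theta_{1/k,k}(\sqrt{1+k}\,g)$ therefore satisfy
\[
|\Omega^k_\theta(g)-\Omega^k_{\theta'}(g')|\le\sqrt{1+1/k}\;|g-g'|+\delta ~.
\]
For $X\sim\mu^\theta$, let $G_k:=(X+\sqrt kG)/\sqrt{1+k}$. Then $\Omega_\theta^k(G_k)$ has law $\mu^\theta_{1/k}$, and $\E|G_k-G|\to0$. Consequently $\Omega_\theta^k(0)$ is bounded in $k$, and the law of $\Omega^k_\theta(G)$ converges weakly to $\mu^\theta$. By separability, a subsequence of these equi-Lipschitz maps converges pointwise on $\Theta\times\R^m$. The limit has the required properties.
\end{proof}

\section{Completing the construction}\label{sec3}

In this section we prove the following statement.

\begin{thm}\label{thm:star}
Let $\nu$ be a log-concave measure on $\R^n$, $n\ge2$. There exist $d\le Cn\log n$, an exponential star $(\St_I,\varsigma)$, with $I$ finite if $\nu$ has compact support, and a map $\widetilde T:\R^d\times\St_I\to\R^n$ pushing forward $\gamma_d\otimes\varsigma$ onto $\nu$ which is $C\psi_\nu\sqrt{\log n}$-Lipschitz in each variable.
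\end{thm}

The map of Theorem \ref{thm:main2} is then $T(g,z):=\widetilde T(g,\Sigma(z))$. The increasing map from $\eta$ to $\gamma_1$ is $\sqrt{\pi/2}$-Lipschitz. Applying it in each Gaussian coordinate, and using (\ref{eq:KLS}), we obtain Theorem \ref{thm:main1}.

By scaling, we assume from now on that $\psi_\nu=1/2$. We use the following standard consequences of the isoperimetric inequality (see e.g.\ \cite{Led,Mil}). For Lipschitz functions $\phi$ and Borel sets $A$,
\begin{equation}\label{eq:Cheeger}
\operatorname{Var}_\nu(\phi)\le\int|\nabla\phi|^2d\nu ~,\qquad\int\Big|\phi-\int\phi\,d\nu\Big|d\nu\le\int|\nabla\phi|\,d\nu ~,\qquad\nu(A^1)\ge\min\big(2\nu(A),\tfrac12\big) ~,
\end{equation}
where $A^1$ is the $1$-neighborhood of $A$. In particular $\Cov(\nu)\le\Id$. The notation of Subsection \ref{subsec:heat} now refers to $\mu=\nu$, unless stated otherwise.

\subsection{Forgetting the starting point}

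Let $R:=R_1\circ R_{1,100}$. This is a contraction pushing forward $\nu_{100}$ onto $\nu$. For $x\in\R^n$ and $g=(g_1,\ldots,g_k)\in\R^{nk}$, define
\[
x_0:=x ~,\qquad x_i:=R(x_{i-1}+10g_i) ~,\qquad F_k(x,g):=x_k ~.
\]
This is a variant of the proximal sampler \cite{LST}, with the conditional sampling step replaced by a deterministic map. Clearly $F_k$ pushes forward $\nu\otimes\gamma_{nk}$ onto $\nu$, and
\begin{equation}\label{eq:F}
|F_k(x,g)-F_k(x',g')|\le|x-x'|+10\sqrt k\,|g-g'| ~.
\end{equation}

\begin{prop}\label{prop:forget}
If $X,X'\sim\nu$ and $G\sim\gamma_{nk}$ are independent, then
\[
\E|F_k(X,G)-F_k(X',G)|^2\le2n\,2^{-k} ~.
\]
\end{prop}

\begin{proof}
We first claim that for every unit vector $\xi$,
\begin{equation}\label{eq:third}
\int|DR(y)\xi|^2\,d\nu_{100}(y)\le\frac19 ~.
\end{equation}
Since $R_1$ is a contraction, it suffices to prove this for $R_{1,100}$. For $1\le u\le100$ put $y_u:=R_{u,100}(y)$ and $J_u:=DR_{1,u}(y_u)$. Then $J_1=\Id$ and $\|J_u\|_{op}\le1$. The product $J_u\,DR_{u,100}(y)$ does not depend on $u$. Differentiating it and using (\ref{eq:velocity}) gives $\partial_uJ_u=-J_u(\Id-A_u(y_u))/(2u)$. Hence
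\[
10\,J_{100}\,\xi=\xi+\int_1^{100}J_u\,A_u(y_u)\,\xi\,\frac{du}{2\sqrt u} ~.
\]
If $y\sim\nu_{100}$ then $y_u\sim\nu_u$. Since $0\le A_u\le\Id$, and the expected conditional covariance is at most $\Cov(\nu)\le\Id$, we get
\[
\E|A_u(y_u)\xi|^2\le\E\scalar{A_u(y_u)\xi,\xi}\le1/u ~.
\]
By Minkowski's inequality, $(\E|J_{100}\xi|^2)^{1/2}\le(1+\log10)/10<1/3$. This proves (\ref{eq:third}).

Each point $x_{i-1}+10G_i$ has an absolutely continuous law, so $R$ is almost surely differentiable there and the chain rule applies. The matrices $B_k(x):=\E\,(D_xF_k)^*(D_xF_k)(x,G)$ thus satisfy $B_0=\Id$ and
\[
B_{k+1}=M*\varphi_{100} ~,\qquad M(y):=DR(y)^*\,B_k(R(y))\,DR(y) ~.
\]
Write $\|B\|^2:=\int\|B\|_{HS}^2\,d\nu$. Then $\int\|M\|_{HS}^2\,d\nu_{100}\le\|B_k\|^2$. For any bounded $\phi$, Bessel's inequality gives $|\nabla(\phi*\varphi_s)|^2\le\frac1s\,\phi^2*\varphi_s$. Let $\bar B:=\int B_{k+1}d\nu=\int Md\nu_{100}$. Applying the Poincar\'e inequality to each entry, we find
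\[
\|B_{k+1}-\bar B\|^2\le\tfrac1{100}\|B_k\|^2 ~.
\]
For the mean, we apply (\ref{eq:third}) to the columns of $\bar B$:
\[
\|\bar B\|_{HS}^2=\int\scalar{B_k\circ R\,,\,DR\,\bar B\,DR^*}_{HS}\,d\nu_{100}
\le\|B_k\|\Big(\int\|DR\,\bar B\|_{HS}^2\,d\nu_{100}\Big)^{1/2}\le\frac13\|B_k\|\,\|\bar B\|_{HS} ~.
\]
Therefore $\|B_{k+1}\|^2\le(\frac19+\frac1{100})\|B_k\|^2\le\frac14\|B_k\|^2$, and so $\|B_k\|\le2^{-k}\sqrt n$. Finally, the Poincar\'e inequality in $x$, for fixed $G$, yields
\[
\E|F_k(X,G)-F_k(X',G)|^2\le2\int\operatorname{tr}B_k\,d\nu\le2\sqrt n\,\|B_k\|\le2n\,2^{-k} ~. \qedhere
\]
\end{proof}

\subsection{Rounding the starting point}

Fix $k:=\lceil\log_2n\rceil$ and $\Lambda:=11\sqrt k$. Partition $\R^n$ into a grid of half-open cubes of diameter $1$. Let $\Q$ be the set of cubes with $p_Q:=\nu(Q)>0$, and call two cubes adjacent if their distance is at most $1$. This graph is locally finite, and is finite if $\nu$ has compact support. Hypothesis (a) of Theorem \ref{thm:main3} follows from the last inequality in (\ref{eq:Cheeger}).

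Let $\nu^Q$ be $\nu$ conditioned on $Q$. It is log-concave, and its support has diameter at most $1$. For $\mu=\nu^Q$ we therefore have $A_2\le\frac12\Id$, so by (\ref{eq:velocity}) the potential of $\nu^Q*\varphi_2$ is $\frac14$-convex. Proposition \ref{prop:param} and (\ref{eq:R}) then give a $2$-Lipschitz map $E_Q$ pushing forward $\gamma_n$ onto $\nu^Q$. By continuity, $E_Q$ takes values in the closure of $Q$. With $m:=n(k+1)$, define
\[
\Phi_Q(g_0,g):=\Lambda^{-1}F_k\big(E_Q(g_0),g\big) ~,\qquad(g_0,g)\in\R^n\times\R^{nk}=\R^m ~.
\]
By (\ref{eq:F}), these maps are $1$-Lipschitz, since $4+100k\le\Lambda^2$. For adjacent cubes, $|\Phi_Q-\Phi_{Q'}|\le3/\Lambda$, which gives (b). For any $x\in Q$ and $x'\in Q'$,
\[
\Lambda\,|\Phi_Q(g_0,g)-\Phi_{Q'}(g_0,g)|\le2+|F_k(x,g)-F_k(x',g)| ~.
\]
By Proposition \ref{prop:forget}, the sum in (c) is thus at most $(2+\sqrt2)^2/\Lambda^2\le1$. Lastly, $\sum_Qp_Q(\Lambda\Phi_Q)_*\gamma_m=\nu$.

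We apply Theorem \ref{thm:main3} and rescale by $\Lambda$. This gives an exponential star and a map $Y:\R^m\times\St_I\to\R^n$, which is $K\Lambda$-Lipschitz in each variable, and whose law $\lambda$ satisfies
\begin{equation}\label{eq:almost}
\lambda*\varphi_t=f\,\nu_t ~,\qquad K^{-1}\le f\le K ~,\qquad t:=\sigma\Lambda^2 ~.
\end{equation}

\subsection{Removing a bounded density}

The last step uses the linear interpolation of Dacorogna and Moser \cite{DM}. A bounded velocity field is obtained by duality, and Gaussian smoothing makes it Lipschitz.

\begin{lem}\label{lem:repair}
Let $\rho$ be a log-concave measure on $\R^n$ such that $\int|\phi-\int\phi\,d\rho|\,d\rho\le\kappa\int|\nabla\phi|\,d\rho$ for all $\phi\in C^1_b(\R^n)$. Let $f\rho$ be a probability measure with $K^{-1}\le f\le K$, and let $\tau=\kappa^2$. Then there is an $\exp(2K^4)$-Lipschitz map $\Psi$ pushing forward $(f\rho)*\varphi_\tau$ onto $\rho*\varphi_\tau$.
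\end{lem}

\begin{proof}
Since $1-f$ has mean zero, $|\int\phi(1-f)d\rho|\le K\kappa\int|\nabla\phi|d\rho$ for all $\phi\in C^1_b$. By the Hahn--Banach theorem in $L_1(\rho;\R^n)$, there is a vector field $\xi$ with $|\xi|\le K\kappa$ and
\[
\int\phi\,(1-f)\,d\rho=\int\scalar{\nabla\phi,\xi}\,d\rho\qquad\forall\phi\in C^1_b ~.
\]
For $r\in[0,1]$ let $f_r:=(1-r)f+r$ and $\rho^r:=(f_r\rho)*\varphi_\tau$. Taking $\phi=\varphi_\tau(y-\cdot)$ above, we obtain
\[
\partial_r\rho^r+\nabla\cdot(\rho^rZ_r)=0 ~,\qquad Z_r(y):=\frac{\E_y\,\xi}{\E_yf_r} ~.
\]
Here $\E_y$ is expectation with respect to the probability measure proportional to $\varphi_\tau(y-x)\rho(dx)$, whose covariance is at most $\tau\Id$. For bounded $\phi$ and a unit vector $e$,
\[
|\partial_e\E_y\phi|=\tau^{-1}\big|\Cov_y(\phi,\scalar{x,e})\big|\le\tau^{-1/2}\|\phi\|_\infty ~.
\]
Thus $\E_y\xi$ is $K$-Lipschitz in $y$, and $\E_yf_r$ is $(K/\kappa)$-Lipschitz and at least $1/K$. It follows that $Z_r$ is bounded, smooth, and Lipschitz with constant $K^2+K^4\le2K^4$. Its flow from time $0$ to time $1$ is the required map.
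\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:star}]
The Gaussian measure satisfies $\E|\phi(G)-\E\phi(G)|\le\sqrt{\pi/2}\,\E|\nabla\phi(G)|$ \cite{Pis}. Apply this to $\phi(x+\sqrt t\,\cdot)$, and apply (\ref{eq:Cheeger}) to $\phi*\varphi_t$. We find that $\rho=\nu_t$ satisfies the assumption of Lemma \ref{lem:repair} with constant $1+\sqrt{\pi t/2}$, and hence with $\kappa=3\sqrt t$. Let $\Psi$ be the resulting map for the density $f$ in (\ref{eq:almost}), with $\tau=9t$. Define
\[
\widetilde T\big((g,g'),\theta\big):=R_{10t}\circ\Psi\big(Y(g,\theta)+\sqrt{10t}\,g'\big) ~,\qquad g\in\R^m,\ g'\in\R^n,\ \theta\in\St_I ~.
\]
The argument of $\Psi$ has law $\lambda*\varphi_{10t}=(f\nu_t)*\varphi_\tau$. The map $\Psi$ takes this to $\nu_{10t}$, and $R_{10t}$ takes $\nu_{10t}$ to $\nu$. The Lipschitz constant in each variable is at most $C\Lambda\le C'\sqrt{\log n}$, and $d=n(k+2)$.
\end{proof}

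\section{Applications}\label{sec4}

In the first two corollaries, $X$ is an isotropic log-concave random vector in $\R^n$, $n\ge2$. By Theorem \ref{thm:star} and (\ref{eq:KLS}), we may write $X=\widetilde T(G,\theta)$, where $G\sim\gamma_d$ and $\theta\sim\varsigma$ are independent, and $\widetilde T$ is $L$-Lipschitz in each variable with $L=C\sqrt{\log n}$.

\begin{cor}\label{cor:decomp}
On a suitable probability space there are an $L$-Lipschitz map $F:\R^d\to\R^n$, a standard Gaussian vector $G$, and a random variable $H\ge0$ independent of $G$, such that
\[
|X-F(G)|\le LH ~,\qquad\P(H>t)\le\tfrac12e^{-t}\quad\forall t\ge0 ~.
\]
In particular, the law of $X$ is bounded below by $\frac12F_*\gamma_d$.
\end{cor}

\begin{proof}
Take $F=\widetilde T(\cdot,o)$ and $H=\dist(o,\theta)$. For the last assertion, note that $X=F(G)$ on the event $\{H=0\}$, which is independent of $G$.
\end{proof}

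Pisier \cite{Pis} proved that for maps $\phi$ from Gaussian space to an arbitrary Banach space,
\begin{equation}\label{eq:Pisier}
\E\|\phi(G)-\E\phi(G)\|\le\frac\pi2\,\E\|D\phi(G)G'\| ~,
\end{equation}
where $G'$ is an independent copy of $G$. We obtain the following extension. For linear $f$ it is the comparison of norms due to Eldan and Lehec \cite{EL}, combined with (\ref{eq:KLS}).

\begin{cor}\label{cor:Pisier}
Let $f$ be a $C^1$ map with bounded derivative from $\R^n$ to a Banach space, and let $G''\sim\gamma_n$ be independent of $X$. Then
\[
\E\|f(X)-\E f(X)\|\le C\sqrt{\log n}\;\E\|Df(X)G''\| ~.
\]
\end{cor}

\begin{proof}
Let $\bar f(\theta):=\E_Gf(\widetilde T(G,\theta))$. For fixed $\theta$, apply (\ref{eq:Pisier}) to the Lipschitz and almost everywhere differentiable map $f\circ\widetilde T(\cdot,\theta)$. Given $(G,\theta)$, the vector $D_g\widetilde T\,G'$ is a centered Gaussian with covariance at most $L^2\Id$. By Jensen's inequality,
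\[
\E\|f(X)-\bar f(\theta)\|\le\frac\pi2L\,\E\|Df(X)G''\| ~.
\]
Integrating along the rays and using $\int_u^\infty e^{-t}dt=e^{-u}$, we also have
\[
\E\|\bar f(\theta)-\bar f(o)\|\le L\sum_aq_a\int_0^\infty e^{-u}\,\E\big\|Df\big(\widetilde T(G,(a,u))\big)\big\|_{op}\,du\le L\,\E\|Df(X)\|_{op} ~.
\]
Finally, $\E\|\bar f(\theta)-\E\bar f(\theta)\|\le2\,\E\|\bar f(\theta)-\bar f(o)\|$, and $\|A\|_{op}\le\sqrt{\pi/2}\,\E\|AG''\|$ for every linear operator $A$.
\end{proof}

The order $\sqrt{\log n}$ is attained in Corollary \ref{cor:Pisier} when $X$ has independent exponential coordinates and $f$ is the identity map into $\ell_\infty^n$.

We now return to the setting of \cite{KM}. At the price of a factor $\sqrt{\log n}$ and of additional source coordinates, the $n$ reflection symmetries assumed there may be replaced by a single one.

\begin{cor}
Let $\nu=\exp(-V)\eta^n$ be a probability measure, with $V$ convex and even and $n\ge2$. Then $\nu$ is the push-forward of some $\eta^I$ by a $C\sqrt{\log n}$-Lipschitz map.
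\end{cor}

\begin{proof}
It is known that $\Cov(\nu)\le\Cov(\eta^n)=2\,\Id$ for such $\nu$ \cite{BK}; this also follows from the correlation inequality for Gaussian mixtures in \cite{ENT}. Now apply (\ref{eq:KLS}) and Theorem \ref{thm:main2}.
\end{proof}

\section{Optimality and final remarks}\label{sec5}

\begin{proof}[Proof of the last assertion of Theorem \ref{thm:main2}]
The bound $\psi_{\eta^n}\le C$ is due to Bobkov and Houdr\'e \cite{BH}. Suppose that $X=T(G,Z)$ has law $\eta^n$, where $(G,Z)\sim\gamma_d\otimes\eta^I$ and $T$ satisfies (\ref{eq:main}). Let $\bar T(z):=\E\,T(G,z)$. Gaussian concentration, applied to each of the $n$ coordinates, gives
\[
\E\|X-\bar T(Z)\|_\infty\le L\sqrt{2\log(2n)} ~.
\]
The map $\bar T$ is $L$-Lipschitz from $\ell_\infty$ to $\ell_2$. If $I$ is finite, averaging over independent random signs $\epsilon_a$ shows that almost everywhere,
\[
\sum_a|\partial_a\bar T|^2=\E\Big|\sum_a\epsilon_a\partial_a\bar T\Big|^2\le L^2 ~.
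\]
The Poincar\'e constant of $\eta^I$ is $4$ (see \cite{BGL}) and $\E\bar T(Z)=0$, so $\E|\bar T(Z)|^2\le4L^2$. For infinite $I$ the same bound follows by conditioning on finitely many coordinates and using martingale convergence. Therefore
\[
\log n\le\sum_{j=1}^n\frac1j=\E\|X\|_\infty\le L\big(\sqrt{2\log(2n)}+2\big) ~,
\]
and $L\ge c\sqrt{\log n}$.
\end{proof}

An $L$-Lipschitz image of $\eta^I$ has Poincar\'e constant at most $4L^2$. Hence the least Lipschitz constant with which a given log-concave $\nu$ can be obtained from some $\eta^I$ lies between
\[
\tfrac12\|\Cov(\nu)\|_{op}^{1/2}\qquad\text{and}\qquad C\sqrt{\log n}\;\|\Cov(\nu)\|_{op}^{1/2} ~.
\]
We have not closed this gap. The logarithm enters only through the number of steps required in Proposition \ref{prop:forget}. The example above shows that it cannot be removed from any construction which uses a single star. That example does not obstruct a dimension-free version of Theorem \ref{thm:main1}, which would imply (\ref{eq:KLS}).

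Our argument also gives no useful bound on the size of $I$. We do not know whether a poly-logarithmic Lipschitz constant can be achieved with the source $\eta^n$ itself.

\end{document}
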